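\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cmtip,all]{xy}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sA}{\mathcal A}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\sZ}{\mathcal Z}
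\newcommand{\et}{{\text{\rm \'et}}}
\newcommand{\Nis}{{\rm Nis}}
\newcommand{\mot}{{\rm mot}}
\newcommand{\syn}{{\rm syn}}
\newcommand{\an}{{\rm an}}
\newcommand{\Sm}{{\rm Sm}}
\newcommand{\CH}{{\rm CH}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[A restriction theorem with arbitrary finite coefficients]{A restriction theorem for motivic cohomology with arbitrary finite coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the restriction map on motivic cohomology modulo $m$ for a proper scheme over a henselian pair, in weights at least the relative dimension over a henselian valuation ring. We prove that its fiber is computed by syntomic cohomology, in all degrees and for every $m$. This extends the restriction isomorphism of Kerz--Esnault--Wittenberg \cite{KEW16}, in particular to $p$-power coefficients in equal characteristic $p$.
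\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a henselian valuation ring, of any rank and any characteristic. The \emph{relative dimension} of a $V$-scheme is the supremum of the numbers $\trdeg(\kappa(x)/\kappa(s))$, where $x$ runs over its points and $s\in\Spec V$ is the image of $x$. For a scheme of finite type it is the largest dimension of a fiber. Let $A$ be a $V$-algebra which is henselian along an ideal $I$, let $X$ be a proper $A$-scheme, and put $Y=X\otimes_AA/I$. In the basic example $A=V$ and $Y$ is the special fiber.

\smallskip

For $m\ge1$ and $j\ge0$, let $\Z/m(j)^\mot(X)$ be the motivic complex of Elmanto--Morrow and Bouis \cite{EM23,Bou24}, with cohomology groups $H^i(X,\Z/m(j))$. For regular schemes over a field, and for smooth schemes over a discrete valuation ring \cite{BoK25}, it is the classical motivic complex. When $m$ is invertible it is the usual cdh-local one \cite{BEM25}. It maps to the syntomic complex $\Z/m(j)^\syn(X)$ of Bhatt--Lurie \cite{BL22}. The latter is $R\Gamma(X_\et,\mu_m^{\otimes j})$ for invertible $m$, and $R\Gamma(X_\et,W_r\Omega^j_{\log})[-j]$ for $m=p^r$ and $X$ regular of characteristic $p$. Our main result is the following.

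\begin{thm}\label{thm.main}
Assume that $X$ has relative dimension at most $j$ over $V$, or that $V$ is a field and $X$ has relative dimension at most $j+1$. Then for every $m\ge1$ the square
\[
\xymatrix{
\Z/m(j)^\mot(X)\ar[r]\ar[d]&\Z/m(j)^\syn(X)\ar[d]\\
\Z/m(j)^\mot(Y)\ar[r]&\Z/m(j)^\syn(Y)
}
\]
is homotopy cartesian. In particular, if $m$ is invertible in $A$, the restriction map $H^i(X,\Z/m(j))\to H^i(Y,\Z/m(j))$ is an isomorphism for all $i$.
\end{thm}

No regularity, flatness or excellence is assumed, and the proof does not use resolution of singularities or alterations. The bound on the weight is optimal: in relative dimension $d$ the statement can fail in each weight $j<d$, see Example~\ref{ex.tate}.

\smallskip

The theorem of Kerz--Esnault--Wittenberg \cite[Thm.~1.1]{KEW16}, which builds on Saito--Sato \cite{SS10} and on an idea of Bloch \cite[App.]{EW16}, concerns the bidegree $(i,j)=(2d,d)$. There $A=V$ is an excellent discrete valuation ring with perfect residue field, $m$ is invertible, and $X$ is regular and projective with simple normal crossings reduced special fiber. Remark~\ref{rmk.chow} compares the two statements. Binda--Krishna \cite{BiK21} studied more singular fibers, and Krishna--Rathore \cite{KR26} constructed an integral restriction map for $d=2$. For smooth $X$, L\"uders treated the bidegrees $(j+d,j)$ \cite{Lu19} and proved surjectivity in bidegree $(2d-1,d)$ \cite{Lu18}. For $d=1$ the theorem is close to the local-global principles of Harbater--Hartmann--Krashen \cite{HHK14}. Its form is modeled on the rigidity theorem of Clausen--Mathew--Morrow \cite{CMM21}.

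\smallskip

The last assertion of Theorem~\ref{thm.main} gives \cite[Conj.~10.3]{KEW16} in all weights $j\ge d$. When $m$ is not invertible, \cite[Conj.~10.1]{KEW16} proposes to replace $Y$ by its thickenings, in bidegree $(2d,d)$ and for a generic fiber of characteristic zero. We obtain a statement of this kind in all degrees and all characteristics.

\begin{cor}\label{cor.formal}
Let $V$ be a complete discrete valuation ring with uniformizer $\pi$ and residue field $k$. If $V$ has characteristic $p>0$, assume $[k:k^p]<\infty$. Let $X/V$ be proper with fibers of dimension at most $d$, let $Y_n=X\otimes_VV/\pi^n$, and let $m\ge1$.
\begin{itemize}
\item[1)] For $j\ge d$, the map $\Z/m(j)^\mot(X)\to R\varprojlim_n\Z/m(j)^\mot(Y_n)$ is an isomorphism.
\item[2)] The map of nonconnective $K$-theory spectra $K(X)/m\to{\rm holim}_n\,K(Y_n)/m$ is bijective on $\pi_i$ for $i\ge d-1$ and injective for $i=d-2$.
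\end{itemize}
\end{cor}

Here is a special case in classical terms, where $\sK^M$ denotes the improved Milnor $K$-sheaf.

\begin{cor}\label{cor.chow}
Let $X$ be regular, proper and flat over $\mathbb F_q[[\pi]]$, of pure relative dimension $d$. For every $m\ge1$, prime to $q$ or not, restriction induces an isomorphism
\[
\CH_1(X)/m\xrightarrow{\ \sim\ }\varprojlim_nH^d(Y_\Nis,\sK^M_{Y_n,d}/m).
\]
\end{cor}

Taking for $A$ a local ring, one gets a Beilinson--Lichtenbaum theorem for singular schemes.

\begin{cor}\label{cor.bl}
On a scheme of relative dimension at most $j$ over a valuation ring, one has $\Z/m(j)^\mot\cong\tau^{\le j}\Z/m(j)^\syn$ as complexes of Nisnevich sheaves.
\end{cor}

The proof of Theorem~\ref{thm.main} has two parts. The first, in Sections~\ref{sec.blow} to~\ref{sec.line}, compares algebraic and analytic cohomology of the projective line over a valued field, with coefficients in the motivic complex of a family of varieties. Like Suslin's rigidity theorem \cite{Sus83} it rests on transfers and line bundles on curves. Suslin's argument itself is not available for $p$-torsion in characteristic $p$, so we use homotopies parametrized by $\PP^1$, in the spirit of \cite{AHI25}. The main observation is that the difference between the two cohomologies is insensitive to finite subsets of the line. This allows us to turn an $\A^1$-homotopy into a $\PP^1$-homotopy by means of the rational function $zt/(zt-1)$. The homotopies to which we apply this come from the semi-local simplices of Suslin--Voevodsky and Levine \cite{SV00,Lev08}.

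\smallskip

The second part, in Sections~\ref{sec.val} and~\ref{sec.proof}, applies the first one repeatedly in order to replace function fields by henselian valued fields. For these we conclude by Gabber's affine base change theorem \cite{Gab94} and an argument going back to F.~K.~Schmidt \cite{Sch33}. The corollaries are proved in Section~\ref{sec.special}, and the last section discusses the limits of the theorem.

\section{The complex $\Theta$}\label{sec.theta}

\subsection{Conventions}

By d\'evissage it suffices to prove Theorem~\ref{thm.main} when $m$ is a prime $\ell$, which may be any of the residue characteristics. We put $\Lambda=\Z/\ell$.

Schemes are quasi-compact and quasi-separated. A \emph{complex} on a scheme $T$ is a Nisnevich sheaf with values in the derived $\infty$-category of $\Lambda$-modules. Sections $\sF(T)$, direct images, limits and colimits are always derived. Since Nisnevich descent is an excision condition, $\sF\mapsto\sF(T)$ commutes with colimits. The \emph{stalks} of $\sF$ are its values on henselian local rings which are ind-\'etale over $T$. They detect isomorphisms between bounded below complexes, and between all complexes if $T$ has finite dimension. We refer to \cite[Sec.~3]{CM21} and \cite[Sec.~2]{EHIK21} for these facts and their analogues on cofiltered limits of schemes.

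Let $f$ be a function on $T$. For a complex $\sF$ on $T[1/f]$, we write $\Gamma_!(T,\sF)$ for the sections over $T$ of its extension by zero. We use the same notation for a complex on $T$, after restricting it to $T[1/f]$. Let $\epsilon$ be the morphism from the \'etale site to the Nisnevich site. Extension by zero commutes with $\epsilon_*$, because a henselian local scheme has the same \'etale cohomology as its closed point. Hence proper base change and \cite{Gab94} give
\begin{equation}\label{eq.gabber}
\Gamma_!(T,\epsilon_*\sE)=0
\end{equation}
whenever $T$ is proper over a ring which is henselian along $f$, and $\sE$ is a bounded below complex of \'etale sheaves of $\Lambda$-modules.

On a smooth scheme over a field, or a limit of such, let $\Lambda(n)_\et$ be $\mu_\ell^{\otimes n}$ if $\ell$ is invertible and $\Omega^n_{\log}[-n]$ otherwise. By \cite{Voe11} and \cite{GL00},
\[
\Lambda(n):=\tau^{\le n}\epsilon_*\Lambda(n)_\et
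\]
is Bloch's motivic complex modulo $\ell$. In particular it satisfies homotopy invariance, purity and the projective bundle formula.

\subsection{The cone of the syntomic realization}

Fix $j\ge0$ and put
\[
\Theta(T)=\Theta_j(T)=\cone\big(\Lambda(j)^\mot(T)\to\Lambda(j)^\syn(T)\big).
\]
Theorem~\ref{thm.main} asserts that $\Theta(X)\to\Theta(Y)$ is an isomorphism. By \cite[Sec.~5]{Bou24}, $\Theta$ is the cdh sheafification of $R\mapsto\tau^{>j}\Lambda(j)^\syn(R)$. The latter functor does not change if one divides $R$ by a henselian ideal, see \cite[Thm.~5.2]{AMMN22} and \cite[Prop.~6.16]{BEM25}. We record what will be used.

\begin{itemize}
\item[$(\Theta1)$] $\Theta$ is a cdh sheaf concentrated in degrees $>j$. It is \emph{finitary}: it takes cofiltered limits of schemes with affine transition maps to colimits.
\item[$(\Theta2)$] If $W$ is a henselian valuation ring with residue field $\kappa$, then $\Theta(W)\cong\Theta(\kappa)$.
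\item[$(\Theta3)$] For a field $E$ one has $\Theta(E)=\tau^{>j}R\Gamma(E_\et,\Lambda(j)_\et)$.
\end{itemize}

Let $\Psi$ be a finitary cdh sheaf on schemes over some base. For an integral scheme $U$, put $\Psi({\rm RZ}(U))=\colim\Psi(U')$, where $U'$ runs over the blow-ups of $U$ in nonzero ideals of finite type. This is the Nisnevich cohomology of the Riemann--Zariski space ${\rm RZ}(U)=\varprojlim U'$. The stalks of its coefficients are the values of $\Psi$ on henselian valuation rings whose fraction fields are algebraic over the function field of $U$. The next lemma is a standard argument, compare \cite[Sec.~2.4]{EHIK21}.

\begin{lem}\label{lem.rz}
Let $\Psi$ be a finitary cdh sheaf which is uniformly bounded below. Let $\mathcal C$ be a class of schemes which is stable under taking closed subschemes, and under the above blow-ups of its integral members. If $\Psi({\rm RZ}(U))=0$ for all integral $U\in\mathcal C$, then $\Psi$ vanishes on $\mathcal C$.
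\end{lem}

\begin{proof}
Otherwise choose $U\in\mathcal C$ and $0\ne\alpha\in H^n\Psi(U)$ with $n$ minimal. As $\Psi$ is finitary, Zorn's lemma allows us to assume that $\alpha$ vanishes on every proper closed subscheme of $U$. Then $U$ is reduced. It is irreducible by the Mayer--Vietoris sequence for closed coverings and the minimality of $n$. For the same reason, if $U'\to U$ is a blow-up with center $Z$, the map $H^n\Psi(U)\to H^n\Psi(U')\oplus H^n\Psi(Z)$ is injective. So $\alpha$ is nonzero on every $U'$, a contradiction.
\end{proof}

\section{Admissible blow-ups}\label{sec.blow}

In Sections~\ref{sec.blow} to~\ref{sec.line}, the henselian valuation ring $V$ has rank one. We denote by $K$ its fraction field and by $\pi$ a nonzero element of its maximal ideal, and $\Gamma_!$ refers to the function $\pi$.

An \emph{admissible blow-up} of a $V$-scheme $T$ is the blow-up in an ideal of finite type containing a power of $\pi$. For a complex $\sF$ on $T_K$ put
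\[
\delta(T,\sF)=\colim_{T'}\Gamma_!(T',\sF),\qquad
\sF^\an(T)=\cone\big(\delta(T,\sF)\to\sF(T_K)\big),
\]
where $T'$ runs over the admissible blow-ups. Both are contravariant in $T$ and commute with colimits in $\sF$.

Let $\langle T\rangle$ be the limit of the Nisnevich topoi of the $T'$, and let $\langle T\rangle_0$ be its closed part $\pi=0$. We call the local rings of $\langle T\rangle$ at the points of $\langle T\rangle_0$ the \emph{analytic points} of $T$. An analytic point $B^+$ is a henselian local ring without $\pi$-torsion, in which every finitely generated ideal containing a power of $\pi$ is principal. By \cite[Ch.~0, Sec.~8.7]{FK18}, the ring $B=B^+[1/\pi]$ is local with maximal ideal $\mathfrak n=\bigcap_n\pi^nB^+$, and $W=B^+/\mathfrak n$ is a valuation ring of the field $L=B/\mathfrak n=W[1/\pi]$. Both $B$ and $W$ are henselian. By construction, $\sF^\an(T)$ is the cohomology of a complex on $\langle T\rangle_0$ whose stalk at $B^+$ is the stalk $\sF(B)$ of $\sF$.

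\smallskip

Now let $T$ be of finite type over $V$, let $g:\PP^1_T\to T$ be the projection and let $\sF$ be a complex on $\PP^1_{T_K}$. We define $\Phi(T,\sF)$ to be the fiber of the natural map
\begin{equation}\label{eq.comp}
(g_*\sF)^\an(T)\to\sF^\an(\PP^1_T).
\end{equation}
This map comes from a map of complexes on $\langle T\rangle_0$ with stalks $\sF(\PP^1_B)\to\sF^\an(\PP^1_{B^+})$. Indeed, an admissible blow-up of $\PP^1_{B^+}$ is defined at a finite level, and by \cite{RG71} every admissible blow-up of an \'etale neighborhood is dominated by one which is pulled back from the base.

\begin{lem}\label{lem.blow}
Let $B^+$ be an analytic point of $T$.
\begin{itemize}
\item[(i)] If $\sF$ vanishes outside a closed subscheme $D$ which is finite over $T_K$, then $\Phi(T,\sF)=0$.
\item[(ii)] For a complex $\sF$ on $\PP^1_B$, the complex $\sF^\an(\PP^1_{B^+})$ does not change if $B^+$ is localized at the prime ideal $\sqrt{\pi B^+}$, that is, if $W$ is replaced by its coarsening of rank one. If $\sF$ is bounded and lives in degrees $\le q$, then $\sF^\an(\PP^1_{B^+})$ lives in degrees $\le q+1$.
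\end{itemize}
\end{lem}

\begin{proof}
Since $\mathfrak n=\pi\mathfrak n$, a $B^+$-scheme without $\pi$-torsion becomes flat over $W$ after base change. If it is of finite type, its fibers over $W$ therefore have dimension at most that of its fiber over $L$.

(i) We must show that $\delta(\PP^1_{B^+},\sF)=0$ for every $B^+$. By the above, the closure $\bar D$ of $D_B$ in an admissible blow-up has finite closed fiber. So it is finite over $B^+$, and is a disjoint union of henselian local schemes whose closed points satisfy $\pi=0$. Thus $\Gamma_!(\bar D,-)=0$.

(ii) Let $\Sigma=B^+\setminus\sqrt{\pi B^+}$. All powers of an element of $\Sigma$ divide $\pi$. Hence, for an analytic point $B'^+$ of $\PP^1_{B^+}$, the element $\pi$ is not a unit in $\Sigma^{-1}B'^+$. This ring is henselian local, being the inverse image in $B'$ of a coarsening of a henselian valuation ring. It follows that the extension by zero of $\sF$ to $\langle\PP^1_{B^+}\rangle$ is the direct image of its restriction to $\langle\PP^1_{\Sigma^{-1}B^+}\rangle$. This proves the first assertion. If $W$ has rank one, then $\langle\PP^1_{B^+}\rangle_0$ is a limit of schemes of dimension one, so it has cohomological dimension at most one.
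\end{proof}

\section{Around the Brauer group of a relative curve}\label{sec.brauer}

We use the following form of a theorem of Artin. Let $Z$ be a projective scheme of finite presentation over a henselian local ring, whose closed fiber $Z_0$ has dimension at most one. Then
\begin{equation}\label{eq.artin}
H^2(Z_\et,\Gm)_{\rm tors}\to H^2(Z_{0,\et},\Gm)\quad\text{is injective.}
\end{equation}
For classes of Azumaya algebras this is part of \cite[Thm.~1.8]{CTOP02}, and every torsion class is of this kind by a theorem of Gabber \cite{dJ}. There is no restriction on the order of the class.

Let $B^+$ be an analytic point of a $V$-scheme $T$ of finite type with $T_K$ smooth. Then $B$ is a regular local ring.

\begin{lem}\label{lem.brauer}
Assume that $W$ has rank one. Let $Z\to\PP^1_B$ be finite and let $\beta\in H^2(Z_\et,\Gm)$ be killed by $\ell$. If $\beta$ vanishes on $Z\times_{\PP^1_B}B'$ for every analytic point $B'^+$ of $\PP^1_{B^+}$, then $\beta=0$.
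\end{lem}

\begin{proof}
By quasi-compactness there is an admissible blow-up $P'$ of $\PP^1_{B^+}$ such that $\beta$ vanishes over the generic fiber of a Nisnevich neighborhood of each point of $P'$ at which $\pi=0$. Extend $Z_L$ to a flat $W$-scheme $\sZ$ which is finite over the closure of $\PP^1_L$ in $P'$. It is projective over $W$ and has dimension at most two.

We claim that $H^2(\sZ_\Nis,\Gm)=0$. Let $D$ run over the closed subsets of $\sZ$ which are finite over $W$. The limit $R$ of the schemes $\sZ\setminus D$ consists of the finitely many points which are not closed in their fibers. It is semi-local of dimension at most one, so $H^2(R_\Nis,\Gm)=0$. As $D$ is a disjoint union of henselian local schemes, we have
\[
H^2_D(\sZ_\Nis,\Gm)=\bigoplus_x\Pic(\Spec\sO^h_{\sZ,x}\setminus D),
\]
where $x$ runs over the closed points of $D$. The colimit over $D$ is a sum of Picard groups of ind-\'etale affine $R$-schemes. These vanish, since an affine \'etale $R$-scheme is semi-local. The claim follows.

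The class $\beta$ defines a section $s$ of $(R^2\epsilon_*\Gm)[\ell]$ over $Z_L$, which by the choice of $P'$ extends by zero to $\sZ$. Let $\sK$ be the fiber of $\ell:\Gm\to\Gm$ on $\sZ_\et$. By Hilbert's Theorem~90, $R^2\epsilon_*\sK=(R^2\epsilon_*\Gm)[\ell]$, and $\tau^{\le1}\epsilon_*\sK$ is the fiber of $\ell$ on the Nisnevich sheaf $\Gm$. By the claim and $\dim\sZ\le2$, the latter has no $H^3$. So $s$ comes from a torsion class $\beta'\in H^2(\sZ_\et,\Gm)$.

On a scheme of dimension at most one, a class in $H^2_\et(\Gm)$ which is locally trivial for the Nisnevich topology is trivial. Hence $\beta'$ vanishes on the closed fiber, and $\beta'=0$ by \eqref{eq.artin}. So $s=0$, and $\beta$ vanishes on $Z_L$. Finally, \eqref{eq.artin} applied over $B$ gives $\beta=0$.
\end{proof}

\begin{prop}\label{prop.curve}
Let $u:U\to\PP^1_B$ be separated and \'etale, let $\sE=u_!\Lambda(1)_\et$ and $\sT=\tau^{\le1}\epsilon_*\sE$. Then the map
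\[
\tau^{\le2}\big(\sT(\PP^1_B)\big)\to\sT^\an(\PP^1_{B^+})
\]
is an isomorphism.
\end{prop}

\begin{proof}
By Lemma~\ref{lem.blow}(ii) the target lives in degrees $\le2$, and we may assume that $W$ has rank one. By \eqref{eq.gabber} we have $(\epsilon_*\sE)^\an(\PP^1_{B^+})=R\Gamma(\PP^1_{B,\et},\sE)$. Consider the triangle $\sT\to\epsilon_*\sE\to\tau^{\ge2}\epsilon_*\sE$. It shows that in degrees $\le1$ both sides are the \'etale cohomology of $\sE$. In degree $2$, the source consists of the classes in $H^2(\PP^1_{B,\et},\sE)$ which vanish in all Nisnevich stalks. The target consists of the classes which vanish over all the rings $B'$.

Let $\alpha$ be a class of the second kind. Factor $u$ as an open immersion followed by a finite morphism $h:Z\to\PP^1_B$. On the regular scheme $U$ the complex $\Lambda(1)_\et$ is the fiber of $\ell$ on $\Gm$, so there is a map $\sE\to h_*\Gm$. It is injective on $R^2\epsilon_*$. Indeed, if $R$ is henselian local and $Z_R=\coprod\Spec R_i$, its stalk at $R$ is the inclusion into $\bigoplus\Br(R_i)$ of the sum of the groups $\Br(R_i)[\ell]$ for which the closed point of $R_i$ lies over $U$. The image of $\alpha$ in $H^2(Z_\et,\Gm)$ is zero by Lemma~\ref{lem.brauer}. Hence $\alpha$ vanishes in all stalks.
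\end{proof}

\section{Invariance under $\PP^1$-homotopies}\label{sec.hom}

Let $S$ be either $\Spec V$ or $\PP^1_V$. Let $\Sm$ be the category of smooth separated $S_K$-schemes of finite type, and let $\sS$ be the category of $S$-schemes $T$ of finite type with $T_K\in\Sm$. A complex $M$ on $\Sm$ gives rise to a presheaf of complexes $M^\an$ on $\sS$. We write $g_*M=M(\PP^1\times-)$.

\begin{thm}\label{thm.hom}
Let $Q$ be a complex on $\Sm$, let $n\ge0$ and let $M=\underline{\rm Hom}(Q,\Lambda(n))$. Then the two maps
\[
0^*,\ \infty^*:M^\an(\PP^1\times-)\to M^\an
\]
are equal in the derived category of presheaves on $\sS$.
\end{thm}

On $M$ itself, both maps are obtained by multiplying with $c_1(\sO(1))$ and pushing forward along $\PP^1$. We shall use Proposition~\ref{prop.curve} to give a meaning to this formula on $M^\an$.

\begin{proof}
{\it Step 1: twisting with transfers.} For $U\in\Sm$ put
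\[
\sT(U)=\tau^{\le1}\epsilon_*\big(\Lambda_\et[U]\otimes\Lambda(1)_\et\big),\qquad
\sP(U)=\tau^{\le2}g_*\sT(U),
\]
where $\Lambda_\et[U]$ is the free \'etale sheaf on $U$. Extend $\sT$ and $\sP$ to $\Lambda$-linear colimit preserving functors on the derived category of presheaves on $\Sm$. For every object $\sA$ of this category and every $T\in\sS$, the natural map
\begin{equation}\label{eq.alg}
\sP(\sA)^\an(T)\to\sT(\sA)^\an(\PP^1_T)
\end{equation}
is an isomorphism. It is enough to check this for $\sA$ represented by $U$, and at an analytic point $B^+$ of $T$. Since $U$ is separated and $\PP^1_B$ is normal, the sheaf defined by $U$ on the small \'etale site of $\PP^1_B$ embeds into the direct image of its generic fiber. It is therefore represented by a disjoint union of separated \'etale $\PP^1_B$-schemes of finite type, one for each Galois orbit in the generic stalk. So Proposition~\ref{prop.curve} applies.

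\smallskip

{\it Step 2: the trace.} For $U,U'\in\Sm$ the complex $\Lambda[U']\otimes\sT(U)$ lives in degrees $\le1$, so it maps canonically to $\sT(U'\times U)$. Passing to colimits we get maps $\sA'\otimes\sT(\sA)\to\sT(\sA'\otimes\sA)$, and in particular
\[
\mu:\sA\otimes\Lambda(1)\to\sT(\sA).
\]
The map $\mu$ becomes an isomorphism after \'etale sheafification.

Let $R$ be a henselian local ring at which we take a stalk. The restriction of $U$ to the category of connected finite \'etale $R$-schemes is a disjoint union of representable presheaves $\Spec R_i$, and $\sT(U)(R)=\bigoplus\Lambda(1)(R_i)$. Hence $\sT(\sA)(R)$ is obtained by restricting $\sA$ to that category and applying the colimit preserving extension of $R'\mapsto\Lambda(1)(R')$, which is covariant by the norm. In particular, if the stalks of $\sA$ live in degrees $\le n$, then those of $\sT(\sA)$ live in degrees $\le n+1$.

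Maps from a complex in degrees $\le n+1$ to $\Lambda(n+1)$ are the same as maps from its \'etale sheafification to $\Lambda(n+1)_\et$. So the product $\Lambda(n)\otimes\Lambda(1)\to\Lambda(n+1)$ factors uniquely through $\mu$. Put $M'=\underline{\rm Hom}(Q,\Lambda(n+1))$. The composite
\[
Q\otimes\sT(M)\to\sT(Q\otimes M)\to\sT(\Lambda(n))\to\Lambda(n+1)
\]
gives a map $\sT(M)\to M'$ whose composite with $\mu$ is the product. We define
\[
\tr:\sP(M)[2]\to g_*\sT(M)[2]\to g_*M'[2]\to M,
\]
where the last arrow is the push-forward given by the projective bundle formula.

\smallskip

{\it Step 3: germs along a section.} Let $a$ be the section $0$ or $\infty$ of $\PP^1$. For $U\in\Sm$ put $\sA_a(U)=(a^{-1}\sA)(U)$, where $a^{-1}$ is the inverse image from the small site of $\PP^1_U$ to that of $U$. The class of the divisor $a$ is a map $a_*\Lambda\to\Lambda(1)[2]$. Together with $\mu$ it gives maps
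\[
\sA\to a_*a^{-1}\sA\to\sT(\sA)[2]
\]
on $\PP^1_U$, natural in $U$. Their composite is multiplication by $c_1(\sO(1))$, and does not depend on $a$. The second one induces $\sA_a\to g_*\sT(\sA)[2]$. For representable $\sA$ the source is a sheaf in degree $0$, so this map lifts canonically to $\sP(\sA)[2]$. By colimits we get $c_a:\sA_a\to\sP(\sA)[2]$ for all $\sA$.

We claim that $\tr\circ c_a:M_a\to M$ is evaluation along $a$. Both maps are retractions of the inclusion $M\to M_a$ of the constant germs. If $z$ is a coordinate vanishing at $a$, then $(z,s)\mapsto sz$ shows that this inclusion is an $\A^1$-homotopy equivalence. As $M$ is $\A^1$-invariant, the claim follows.

\smallskip

{\it Step 4: conclusion.} We have a commutative diagram, natural in $T\in\sS$,
\[
\xymatrix{
&M_a^\an(T)\ar[r]^-{c_a}\ar[d]^{\wr}&\sP(M)^\an(T)[2]\ar[r]^-{\tr}\ar[d]^{\wr}&M^\an(T)\\
M^\an(\PP^1_T)\ar[r]&(a_*a^{-1}M)^\an(\PP^1_T)\ar[r]&\sT(M)^\an(\PP^1_T)[2]\rlap{.}
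}
\]
The vertical maps are isomorphisms by Lemma~\ref{lem.blow}(i) and \eqref{eq.alg}. By Step~3 the resulting map $M^\an(\PP^1_T)\to M^\an(T)$ is $a^*$. It does not depend on $a$, because the composite of the bottom row does not.
\end{proof}

\section{Motivic complexes over the projective line}\label{sec.line}

Let $C=\PP^1_V$, with function field $F=K(t)$ and generic point $\eta$. A complex $\sG$ on $\Spec F$ is the same as a diagram of complexes of $\Lambda$-modules indexed by the finite separable extensions of $F$. Put
\[
\delta(\sG)=\delta(C,\eta_*\sG).
\]
This functor commutes with colimits. By Lemma~\ref{lem.blow}(i), for any complex $\sF$ on $C_K$ we have $\Phi(\Spec V,\sF)=\delta(C,\sF)=\delta(\eta^*\sF)$.

\begin{thm}\label{thm.line}
Let $E/F$ be a field extension of transcendence degree less than $j$. Then $\delta\big(\Theta(E\otimes_F-)\big)=0$.
\end{thm}

Fix integers $n>r$ and a closed subset $Z\subset\PP^r_F$, with closure $\bar Z$ in $\PP^r\times C_K$. For a smooth $C_K$-scheme $\Omega$ put
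\[
N(\Omega)=N_Z(\Omega)=R\Gamma_{\bar Z\times_{C_K}\Omega}\big(\PP^r\times\Omega,\Lambda(n)\big).
\]
We also write $N$ for the induced complex on $\Spec F$. Let $\hat\Delta^q$ be the semi-localization of the algebraic simplex $\Delta^q_F$ at its vertices, and let $\hat N$ be the complex on $\Spec F$ obtained as the geometric realization of $q\mapsto N(\hat\Delta^q\times_F-)$. We show that $\delta(N)\to\delta(\hat N)$ is both zero and injective.

\begin{lem}\label{lem.zero}
The map $N\to\hat N$ of complexes on $\Spec F$ is zero.
\end{lem}

\begin{proof}
For $F'/F$ finite and separable, let $N^q(F')$ be the colimit of the complexes $R\Gamma_G(\PP^r\times\Delta^q_{F'},\Lambda(n))$, where $G$ runs over the closed subsets of $Z\times_F\Delta^q_{F'}$ which meet $\PP^r\times\sigma$ in codimension at least $n$ for every face $\sigma$. The map
\[
|N^\bullet|\to|N(\Delta^\bullet_F\times_F-)|\cong N
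\]
is an isomorphism. Indeed, for a smooth variety without supports, in place of the pair $(\PP^r,Z)$, this is the degeneration of the homotopy coniveau tower of motivic cohomology \cite[Sec.~6.5]{Lev08}. (It passes from a perfect field to any field by a limit.) By purity the source is Bloch's cycle complex of $Z$, so our case follows from the cases of $\PP^r$ and $\PP^r\setminus Z$ by the localization theorem \cite{Blo94}.

Since $n>r$, a subset $G$ as above has empty fiber over each vertex. Its image in $\Delta^q_F$ is closed, so $G$ does not meet $\PP^r\times\hat\Delta^q_{F'}$. Hence the simplicial map $N^\bullet\to N(\hat\Delta^\bullet\times_F-)$ factors through cohomology with empty supports.
\end{proof}

\begin{lem}\label{lem.inj}
The map $\delta(N)\to\delta(\hat N)$ is injective on cohomology.
\end{lem}

\begin{proof}
Let $\sS$ be the category of Section~\ref{sec.hom} for $S=\Spec V$. For $T\in\sS$ and a smooth separated morphism $\omega:\Omega\to C_K\times T_K$ put $\Phi(T,\Omega)=\Phi(T,\omega_*N|_\Omega)$. This is a contravariant functor of the pair $(T,\Omega)$, which we represent by a complex of presheaves. Put
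\[
\Phi(T)=\colim_D\Phi\big(T,(C_K\times T_K)\setminus D\big),
\]
where $D$ runs over the closed subsets which are finite over $T_K$. By Lemma~\ref{lem.blow}(i) the transition maps are quasi-isomorphisms. So $\Phi(\Spec V)=\delta(N)$, and there is a triangle
\begin{equation}\label{eq.phi}
\Phi(T)\to(g_*N)^\an(T)\to N^\an(C\times T).
\end{equation}

{\it Step 1: a retraction.} Theorem~\ref{thm.hom} applies to the second term of \eqref{eq.phi} with $S=\Spec V$, and to the third with $S=C$. So the natural transformation $\infty^*-0^*$ vanishes on both, and its square vanishes on $\Phi$. In other words, consider on $J=\PP^1_V\times\PP^1_V$ the formal sum of sections
\[
e=(\infty,\infty)-(\infty,0)-(0,\infty)+(0,0).
\]
Then $e^*:\Phi(J\times-)\to\Phi$ is zero in the derived category of presheaves on $\sS$.

Let $\bar\Phi(J^q)$ be the quotient of $\Phi(J^q)$ by the degenerate elements, that is, by the images of the $q$ projections $J^q\to J^{q-1}$. It is a natural direct summand. Let ${\rm Sing}\,\Phi$ be the direct sum total complex of the $\bar\Phi(J^q)$ for the differential $\partial=\sum_{a=1}^q(-1)^{a-1}e_a^*$, where $e_a^*$ is $e^*$ in the $a$-th factor. We claim that $\delta(N)\to{\rm Sing}\,\Phi$ has a retraction.

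To see this we may replace $\Phi$ by a K-injective complex of presheaves. Then there is a natural homotopy $h:\Phi(J\times-)\to\Phi$ with $[d,h]=e^*$. As $e$ has degree zero, we can arrange that $h$ kills the elements which are constant along $J$. The iterate $h^q:\Phi(J^q)\to\Phi(\Spec V)$ then kills degenerate elements. By naturality and induction, $[d,h^q]=(-1)^{q-1}h^{q-1}\partial$. So the maps $h^q$, with suitable signs, form a retraction.

\smallskip

{\it Step 2: reduction to a finite level.} Let $\alpha$ be a cohomology class of $\delta(N)$ which dies in $\delta(\hat N)$. Since $\delta$ commutes with colimits, there are an integer $q_0$ and open subsets $\Omega_q\subset\Delta^q\times C_K$, for $0\le q\le q_0$, with the following properties. Each $\Omega_q$ contains the vertices over $\eta$, the face maps send $\Omega_{q-1}$ to $\Omega_q$, and $\alpha$ dies in the total complex of
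\begin{equation}\label{eq.trunc}
\Phi(\Spec V,\Omega_{q_0})\to\dots\to\Phi(\Spec V,\Omega_1)\to\Phi(\Spec V,\Omega_0)\cong\delta(N).
\end{equation}
As $K$ is infinite, we may translate the function $t$ so that each $\Omega_q$ contains the vertices over $t=0$. By Step~1 it suffices to map \eqref{eq.trunc} to ${\rm Sing}\,\Phi$ by a map which is the identity on $\delta(N)$.

\smallskip

{\it Step 3: the substitution.} Consider the rational function
\[
\lambda(t;z,z')=\frac{zt}{zt-1}\cdot\frac{z't}{z't-1}
\]
on $C_K\times J_K$. It is regular outside a closed subset which is finite over $J_K$. It equals $1$ over $(\infty,\infty)$, and $0$ over the other three sections occurring in $e$. Its restriction to the fiber over any point of $J_K$ is a rational function of $t$ which is regular at $t=0$, with value $0$ or $1$ there. Let $\lambda_a$ be the function $\lambda$ in the $a$-th factor of $J^q$. Define a rational map $\sigma_q:C_K\times J_K^q\dashrightarrow\Delta^q\times C_K$ over $C_K$ by the barycentric coordinates
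\[
\big(1-\lambda_1,\ \lambda_1(1-\lambda_2),\ \dots,\ \lambda_1\cdots\lambda_{q-1}(1-\lambda_q),\ \lambda_1\cdots\lambda_q\big).
\]
On the fiber over any point of $J^q_K$, this map extends to $t=0$ and sends this point to a vertex. So it sends the generic point of that fiber into $\Omega_q$. Therefore $\sigma_q$ is a morphism to $\Omega_q$ outside a closed subset which is quasi-finite, hence finite, over $J^q_K$. It induces
\[
\sigma_q^*:\Phi(\Spec V,\Omega_q)\to\bar\Phi(J^q).
\]

Now $e_a^*\sigma_q^*$ is the difference of the maps obtained by setting $\lambda_a=1$ and $\lambda_a=0$. Setting $\lambda_a=1$ gives $\sigma_{q-1}$ followed by the face map of index $a-1$. Setting $\lambda_q=0$ gives $\sigma_{q-1}$ followed by the face map of index $q$. Setting $\lambda_a=0$ for $a<q$ gives a map which does not depend on the last factor, and so produces degenerate elements. Thus $\partial\sigma_q^*=\sigma_{q-1}^*\sum_{i=0}^q(-1)^id_i$, and the $\sigma_q^*$ form the required map.
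\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.line}]
The two lemmas show that $\delta(N_Z)=0$ for every closed $Z\subset\PP^r_F$ and every $n>r$. We may assume that $E$ is the function field of an integral $Z\subset\PP^r_F$, of codimension $c$ say. Take $n=j+c$, which exceeds $r$ because $j>\dim Z$. By the localization theorem the cone of $\colim_{Z'\subsetneq Z}N_{Z'}\to N_Z$ is $\Lambda(j)(E\otimes_F-)[-2c]$. So $\delta$ kills $\Lambda(j)(E\otimes_F-)$. By \eqref{eq.gabber} it also kills $(\epsilon_*\Lambda(j)_\et)(E\otimes_F-)$. We conclude by $(\Theta3)$.
\end{proof}

\section{Direct images from henselian valuation rings}\label{sec.val}

We begin with a variant of F.~K.~Schmidt's theorem on fields with two henselian valuations \cite{Sch33}.

\begin{lem}\label{lem.schmidt}
Let $O$ be a henselian valuation ring of rank one with fraction field $E$. Let $R\subset E$ be a subring with fraction field $E$ which is henselian along an element $f\ne0$. Then $R\subset O$ or $E$ is separably closed.
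\end{lem}

\begin{proof}
Assume $R\not\subset O$. Then $fR$ contains an element $b$ with $|b|>1$. For $a_1,a_2\in R$ with $a_2\ne0$, the elements $b^na_1/(1+b^na_2)$ of $fR$ converge to $a_1/a_2$. So $fR$ is dense in $E$. Let $P\in E[x]$ be monic, separable and irreducible of degree $n$. Choose a monic $P'\in R[x]$ of degree $n$ which is close to $P$ and congruent to $x^{n-1}(x-1)$ modulo $f$. It is irreducible by Krasner's lemma and has a root by Hensel's lemma. Thus $n=1$.
\end{proof}

In the rest of this section $A$ is a ring which is henselian along an element $f$, $X$ is a proper $A$-scheme, and $\Gamma_!$ refers to $f$.

\begin{prop}\label{prop.val}
Let $W$ be a henselian valuation ring of finite rank, let $u:\Spec W\to X$ be a morphism and let $\sG$ be a bounded below complex on $\Spec W$. Assume that the restriction of $\sG$ to the closed point is zero, or that $f$ is not a unit in $W$. Then $\Gamma_!(X,u_*\sG)=0$.
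\end{prop}

\begin{proof}
Filter $\sG$ by the finitely many points of $\Spec W$. The graded piece at the closed point contributes nothing, in either case. So, after passing to a quotient of $W$, we may assume that $W$ is not a field and that $\sG$ is the extension by zero of a complex $\sH$ on $E=\Frac W$. All localizations of $W$ are henselian, so $\sG$ is the direct image of its restriction to the localization of rank one. We may thus assume that $W$ has rank one. We may also assume that $f\ne0$ in $E$, for otherwise $u_*\sG$ vanishes on $X[1/f]$.

Let $x\in X$ be the image of the generic point, and let $E_0$ be the algebraic closure of $\kappa(x)$ in $E$. Then $u$ factors through the henselian valuation ring $W_0=W\cap E_0$. The direct image of $\sG$ on $\Spec W_0$ vanishes at the closed point, since $\sG$ has no sections over finite \'etale $W$-algebras. If $W_0$ is a field we are done. If not, we replace $W$ by $W_0$, so that $E/\kappa(x)$ is algebraic.

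If $\sH$ is of the form $\epsilon_*\sE$, then so is $u_*\sG$, and \eqref{eq.gabber} applies. Replacing $\sH$ by the cone of $\sH\to\epsilon_*\epsilon^*\sH$, we may therefore assume that $\sH$ vanishes on a separable closure of $E$.

We have $(u_*\sG)(X)=\sG(W)=0$. So it remains to show that the stalk of $u_*\sG$ at a henselian local ring $R$ is zero if $f$ is not a unit in $R$. This stalk is $\sG(S)$, where $S=\Spec W\times_X\Spec R$. The affine scheme $S$ is pro-\'etale over $W$, and it suffices to treat each of its connected components. If a component has a point over the closed point of $W$, it is henselian local and $\sG$ vanishes on it. Otherwise it is the spectrum of a separable algebraic extension $E'$ of $E$, with valuation ring $W'$ say. Let $R'$ be the integral closure in $E'$ of the image of $R$. It has fraction field $E'$ and is henselian along $f$. If $R'$ were contained in $W'$, the separatedness of $X$ would give a morphism $\Spec W'\to S$, and the component would have a point over the closed point of $W$. So $E'$ is separably closed by Lemma~\ref{lem.schmidt}, and $\sH(E')=0$.
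\end{proof}

\section{Proof of Theorem~\ref{thm.main}}\label{sec.proof}

For a function $f$ on a scheme $T$, let $\Theta(T,f)$ be the fiber of the restriction map from $\Theta(T)$ to the value of $\Theta$ on the zero scheme of $f$.

\subsection{The case of a single fiber}

\begin{prop}\label{prop.key}
Let $A$ be a ring which is henselian along $f$, and let $X$ be a proper $A$-scheme. Assume that $A[1/f]$ is an algebra over a field $K$ which carries a henselian valuation of rank one, and that the residue fields of $X[1/f]$ have transcendence degree at most $j$ over $K$. Then $\Theta(X,f)=0$.
\end{prop}

For a morphism $u:U\to X[1/f]$ put $\Psi(U)=\Gamma_!(X,u_*\Theta)$. By $(\Theta1)$ this is a finitary cdh sheaf on $X[1/f]$-schemes, concentrated in degrees $>j$. In the next two lemmas, $E$ is a field with a morphism $x:\Spec E\to X[1/f]$, and $\trdeg(E/K)\le j$.

\begin{lem}\label{lem.loc}
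Let $K\subset L\subset E$ be a subfield with a henselian valuation ring $O_L$ of rank one, and let $t\in E$ be transcendental over $L$. If $\Psi(E)\ne0$, there are an algebraic extension $E'/E$ with $\Psi(E')\ne0$, a subfield $L'\subset E'$ which is an algebraic extension of $L(t)$, and a henselian valuation ring $O_{L'}$ of $L'$ of rank one which contains $O_L$.
\end{lem}

\begin{proof}
We use Section~\ref{sec.line} over $O_L$, with $F=L(t)$. Let $\sD$ be the complex $\Psi(E\otimes_F-)$ on $\Spec F$. The functors $\delta$ and $\Gamma_!(X,x_*-)$ are $\Lambda$-linear and commute with colimits. They are defined on diagrams indexed by the finite separable extensions of $F$ and of $E$ respectively, so each is the derived tensor product with a fixed diagram. Hence they can be applied in either order to
\[
(F_1,E_1)\mapsto\Theta(E_1\otimes_FF_1).
\]
One order gives $\delta(\sD)$, and the other gives zero by Theorem~\ref{thm.line}.

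It follows that $(\eta_*\sD)^\an(C)=\sD(F)=\Psi(E)$ is nonzero. So one of the stalks $\Psi(E\otimes_FL')$ is nonzero, where $L'=\Frac B$ for an analytic point $B^+$ of $C$. Here $B$ is a field or a discrete valuation ring, so $B^+$ is a henselian valuation ring of $L'$. It has rank one or two, and we take for $O_{L'}$ its coarsening of rank one. As $\Psi$ is finitary, it is nonzero on some residue field $E'$ of $E\otimes_FL'$.
\end{proof}

\begin{lem}\label{lem.field}
We have $\Psi(E)=0$.
\end{lem}

\begin{proof}
Suppose not. Consider the pairs $(E,W)$ where $E$ is a field as above with $\Psi(E)\ne0$, and $W$ is a henselian valuation ring of $E$ containing the image of $A[1/f]$. One can take $W=E$. Choose a pair for which the residue field $\kappa$ of $W$ has minimal transcendence degree over $K$. We are free to replace $E$ by an algebraic extension on which $\Psi$ is nonzero, and $W$ by its unique extension.

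Let $\bar A$ be the image of $A$ in $\kappa$. Choose $t_1,\dots,t_s\in W$ lifting a transcendence basis of $\kappa/K$, such that $t_1,\dots,t_r$ lift a transcendence basis of $\Frac\bar A$ over $K$. Any subfield of $E$ which is algebraic over $K(t_1,\dots,t_i)$ lies in $W$ and so embeds in $\kappa$.

Apply Lemma~\ref{lem.loc} successively to $t_1,\dots,t_r$, starting with $K$. We may then assume that the algebraic closure $L$ of $K(t_1,\dots,t_r)$ in $E$ has a henselian valuation ring $O_L$ of rank one. We claim that $O_L$ can be chosen so that $\bar A$ is integral over it.

The algebraic closure $L^\sharp$ of $L$ in $\kappa$ is purely inseparable over $L$, as $W$ is henselian. So $L$ and $L^\sharp$ have the same valuations. The integral closure $R$ of $\bar A$ in $L^\sharp$ has fraction field $L^\sharp$ and is henselian along $f\ne0$. By Lemma~\ref{lem.schmidt}, the claim holds unless $L^\sharp$ is separably closed. In that case every valuation is henselian, and it suffices to find a valuation ring of rank one containing $R$. Take a valuation ring $O\supset R$ of $L^\sharp$ in which $f$ is not a unit. Then $O[1/f]$ contains $K$ and so has finite rank. If it is not a field, take its coarsening of rank one. If it is a field, take the localization of $O$ at $\sqrt{fO}$. This proves the claim.

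Now apply Lemma~\ref{lem.loc} successively to $t_{r+1},\dots,t_s$, starting with $O_L$. We may then assume that $\kappa$ is algebraic over a field with a henselian valuation ring of rank one containing $O_L$. The extension $O_\kappa$ of this valuation ring to $\kappa$ is henselian of rank one and contains $\bar A$. Its inverse image $W'\subset W$ is a henselian valuation ring of $E$ of finite rank, and contains the image of $A$.

If $f$ is a unit in $W'$, then $O_\kappa$ contains $K$, and the pair $(E,W')$ contradicts minimality. So $f$ is not a unit in $W'$. As $X/A$ is proper, $x$ extends to $\Spec W'$. Proposition~\ref{prop.val}, applied to the direct image of $\Theta$ from $\Spec E$ to $\Spec W'$, gives $\Psi(E)=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.key}]
Let $W$ be a henselian valuation ring over $X[1/f]$ with residue field $\kappa$, such that $\trdeg(\Frac W/K)\le j$. It has finite rank. By $(\Theta2)$, the map from $\Theta|_W$ to the direct image of $\Theta|_\kappa$ is an isomorphism at the closed point. So $\Psi(W)=\Psi(\kappa)$ by Proposition~\ref{prop.val}, and this vanishes by Lemma~\ref{lem.field}. Apply Lemma~\ref{lem.rz} to the class of $X[1/f]$-schemes whose residue fields have transcendence degree at most $j$ over $K$. We find
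\begin{equation}\label{eq.nis}
\Gamma_!(X,\Theta)=\Psi(X[1/f])=0.
\end{equation}

This holds for every proper $A$-scheme satisfying the hypothesis of the proposition. Let $U$ be an integral one. By $(\Theta2)$, the sheaf $\Theta(-,f)$ vanishes on henselian valuation rings in which $f$ is not a unit. On ${\rm RZ}(U)$ it is therefore the extension by zero of $\Theta$. So its cohomology is the colimit of the $\Gamma_!(U',\Theta)$ over the blow-ups $U'$ of $U$, which is zero by \eqref{eq.nis}. A second application of Lemma~\ref{lem.rz} gives $\Theta(X,f)=0$.
\end{proof}

\subsection{The general case}

We return to the notation of Theorem~\ref{thm.main}. As $\Theta$ is finitary we may assume that $I$ is finitely generated, and then, by induction on the number of generators, that $I=(f)$. We must show that $\Theta(X,f)=0$.

Suppose first that $V$ is a field. Sending a variable $z$ to $f$ makes $A$ an algebra over the henselization of $V[z]$ at $(z)$. Let $K$ be the fraction field of this ring. If $X$ has relative dimension at most $j+1$ over $V$, the residue fields of $X[1/f]$ have transcendence degree at most $j$ over $K$. So Proposition~\ref{prop.key} applies.

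Suppose next that $V$ has finite positive rank. Choose $\pi\in V$ such that $V[1/\pi]$ is the fraction field $K$, which is henselian for the coarsening of rank one of $V$. Descent for closed coverings gives a triangle
\[
\Theta(X,\pi f)\to\Theta(X,f)\to\Theta(X\otimes_VV/\sqrt{\pi V},f).
\]
The first term vanishes by Proposition~\ref{prop.key}, and the third by induction on the rank.

In general, write $X$ as a limit of proper schemes $X_\alpha$ over finitely generated $V$-subalgebras $A_\alpha\subset A$ containing $f$, with $X\to X_\alpha$ scheme-theoretically dominant. Every generic point of $X_\alpha$ comes from $X$. Over a valuation ring the number $\trdeg(\kappa(x)/\kappa(s))$ cannot increase under specialization, so $X_\alpha$ has relative dimension at most $j$. The pair $(A_\alpha,X_\alpha)$ is in turn a limit of finitely presented pairs with the same bound, by semi-continuity of the fiber dimension. Each of these descends, with the same bound, to a henselian valuation subring of $V$ of finite rank. Henselization along $f$ commutes with filtered colimits and $\Theta$ is finitary. So we are reduced to the previous case.

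This proves that the square is cartesian. If $m$ is invertible, its right vertical map is an isomorphism by proper base change and \cite{Gab94}, which gives the last assertion. \qed

\section{Special bases}\label{sec.special}

\begin{proof}[Proof of Corollary~\ref{cor.bl}]
Let $R$ be a henselian local ring which is ind-\'etale over the given scheme, with residue field $\kappa$. It is an algebra of relative dimension at most $j$ over a henselian valuation ring. Theorem~\ref{thm.main} gives $\Theta(R)=\Theta(\kappa)=\tau^{>j}\Lambda(j)^\syn(R)$. So $\Z/m(j)^\mot(R)$ lives in degrees $\le j$ for prime $m$, hence for all $m$. The cone of its map to the syntomic complex lives in degrees $>j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.formal}]
We first check that for all $j\ge0$ and every prime $\ell$,
\begin{equation}\label{eq.cont}
\Lambda(j)^\syn(X)\xrightarrow{\ \sim\ }R\varprojlim_n\Lambda(j)^\syn(Y_n).
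\end{equation}
If $\ell$ is invertible in $V$ this is proper base change. Otherwise the syntomic cohomology of $X$ is that of its $\ell$-adic completion, by \cite[Rmk.~8.4.4]{BL22} and proper base change. The latter is obtained by finitely many functorial extensions and shifts from the complexes $R\Gamma(X,\bigwedge^aL_{X/\Z})/\ell$, see \cite[Sec.~5]{AMMN22} and \cite[Sec.~7.4]{BL22}. The same holds for $Y_n$. As $X$ is noetherian, the limit over $n$ of $R\Gamma(Y_n,\bigwedge^aL_{Y_n/\Z})/\ell$ is the derived $\pi$-completion of $R\Gamma(X,\bigwedge^aL_{X/\Z})/\ell$ \cite[Sec.~4]{Mor18}. But this complex is already complete. In mixed characteristic its cohomology is killed by a power of $\pi$. In equal characteristic its cohomology groups are finite $V$-modules, because $[k:k^p]<\infty$. This proves \eqref{eq.cont}.

As $\Theta_j(Y_n)=\Theta_j(Y)$, it follows that for $m=\ell$ the fiber of the map in 1) is $\Theta_j(X,\pi)[-1]$. It lives in degrees $\ge j+2$, and it vanishes for $j\ge d$ by Theorem~\ref{thm.main}. Both properties extend to all $m$ by d\'evissage. This proves 1).

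By \cite[Thm.~C]{Bou24}, the $K$-theory of $X$ and of $Y_n$ has a natural complete filtration with graded pieces $\Z(j)^\mot[2j]$, for $j\ge0$. So the fiber of the map in 2) has a complete filtration whose $j$-th graded piece vanishes for $j\ge d$, and has homotopy groups only in degrees $\le j-2$. Hence this fiber has no homotopy groups in degrees $\ge d-2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.chow}]
As $X$ is regular and equicharacteristic, $H^{2d}(X,\Z/m(d))=\CH_1(X)/m$. The $d$-th cohomology sheaf of $\Z/m(d)^\mot$ on $Y_n$ is $\sK^M_{Y_n,d}/m$ \cite{EM23}. So by Corollary~\ref{cor.bl} and $\dim Y=d$, we have $H^{2d}(Y_n,\Z/m(d))=H^d(Y_\Nis,\sK^M_{Y_n,d}/m)$. The syntomic cohomology groups of $Y_n$ are finite, by the description in the previous proof, and the cone of $\Z/m(d)^\mot(Y_n)\to\Z/m(d)^\syn(Y_n)$ does not depend on $n$. Hence the system $H^{2d-1}(Y_n,\Z/m(d))$ is an extension of a system of finite groups by one with surjective transition maps. Its $\varprojlim^1$ vanishes, and we conclude by Corollary~\ref{cor.formal}.
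\end{proof}

\begin{rmk}\label{rmk.chow}
Let $X/V$ and $m$ be as in \cite[Thm.~1.1]{KEW16}, without the additional hypotheses of its part 1). We explain why our restriction map in bidegree $(2d,d)$ is the map $\rho$ considered there. As $m$ is invertible, motivic cohomology modulo $m$ is represented by an oriented motivic ring spectrum compatible with base change \cite{BEM25}. So it has Gysin maps for projective local complete intersection morphisms \cite{Deg18}. Attach to an integral one-cycle on $X$ the direct image of $1$ from its normalization. This respects rational equivalence. Indeed, given a rational function on an integral surface in $X$, take a resolution of the surface on which its divisor $\sum n_iD_i$ has regular components. Then $\sum n_ic_1(\sO(D_i))=0$, and the direct image of $c_1(\sO(D_i))$ is the class of the direct image of the cycle $D_i$. (For a contracted $D_i$ it factors through cohomology of negative weight.) We get
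\[
\CH_1(X)/m\to H^{2d}(X,\Z/m(d))\xrightarrow{\ \sim\ }H^{2d}(Y_{\rm red},\Z/m(d)).
\]
By base change for Gysin maps, the composite sends a cycle in general position to its intersection with $Y_{\rm red}$. So $\rho$ always exists. It is bijective by part 2) of \cite[Thm.~1.1]{KEW16}, and hence so is the first arrow.
\end{rmk}

\section{Open problems}

We first show that two natural strengthenings of Theorem~\ref{thm.main} are false.

\begin{ex}\label{ex.tate}
Let $X_1$ be a regular projective model of a Tate curve over $\mathbb C[[\pi]]$ whose special fiber $Y_1$ is a polygon. Then $H^1(X_1,\Z/m(0))=0$, whereas $H^1(Y_1,\Z/m(0))=H^1_{\rm cdh}(Y_1,\Z/m)=\Z/m$. Let $X=X_1\times\PP^{d-1}$ and $m>1$. By the projective bundle formula, the restriction map is not surjective in bidegree $(2j+1,j)$ for any $0\le j<d$. For $d=1$ this also shows that the case $i-j=d$ of \cite[Conj.~10.3]{KEW16} has to be read with $j\ge d$.
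\end{ex}

\begin{ex}
The relative dimension over $V$ cannot be replaced by the dimension of the fibers over $A$. Let $A$ be the henselization of a normal complex surface singularity whose resolution has a polygon as exceptional divisor, and let $X=\Spec A$. Then $H^2(X,\Z/m(0))=\Z/m$ by cdh descent, and this group vanishes for the closed point. Theorem~\ref{thm.main} applies here exactly in the weights $j\ge1$.
\end{ex}

Our hypothesis bounds transcendence degrees, and this is used in Lemma~\ref{lem.zero}. The proof therefore says nothing about a base such as $k[[x,y,z]]$.

\begin{ques}
Is the square of Theorem~\ref{thm.main} cartesian for every noetherian henselian pair $(A,I)$ and every proper $A$-scheme $X$ of Krull dimension at most $j+1$?
\end{ques}

\begin{thebibliography}{AMMN22}

\bibitem[AHI25]{AHI25} Annala, T., Hoyois, M., Iwasa, R.: {\it Algebraic cobordism and a Conner--Floyd isomorphism for algebraic $K$-theory}, J. Amer. Math. Soc. {\bf 38} (2025).

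\bibitem[AMMN22]{AMMN22} Antieau, B., Mathew, A., Morrow, M., Nikolaus, T.: {\it On the Beilinson fiber square}, Duke Math. J. {\bf 171} (2022).

\bibitem[BEM25]{BEM25} Bachmann, T., Elmanto, E., Morrow, M.: {\it $\A^1$-invariant motivic cohomology of schemes}, arXiv:2508.09915.

\bibitem[BL22]{BL22} Bhatt, B., Lurie, J.: {\it Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BiK21]{BiK21} Binda, F., Krishna, A.: {\it Rigidity for relative $0$-cycles}, Ann. Sc. Norm. Super. Pisa {\bf 22} (2021).

\bibitem[Blo94]{Blo94} Bloch, S.: {\it The moving lemma for higher Chow groups}, J. Algebraic Geom. {\bf 3} (1994).

\bibitem[Bou24]{Bou24} Bouis, T.: {\it Motivic cohomology of mixed characteristic schemes}, arXiv:2412.06635.

\bibitem[BoK25]{BoK25} Bouis, T., Kundu, A.: {\it Beilinson--Lichtenbaum phenomenon for motivic cohomology}, arXiv:2506.09910.

\bibitem[CM21]{CM21} Clausen, D., Mathew, A.: {\it Hyperdescent and \'etale $K$-theory}, Invent. math. {\bf 225} (2021).

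\bibitem[CMM21]{CMM21} Clausen, D., Mathew, A., Morrow, M.: {\it $K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. {\bf 34} (2021).

\bibitem[CTOP02]{CTOP02} Colliot-Th\'el\`ene, J.-L., Ojanguren, M., Parimala, R.: {\it Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes}, in Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res. (2002).

\bibitem[Deg18]{Deg18} D\'eglise, F.: {\it Bivariant theories in motivic stable homotopy}, Doc. Math. {\bf 23} (2018).

\bibitem[dJ]{dJ} de Jong, A. J.: {\it A result of Gabber}, preprint. See also Ch.~4 of Colliot-Th\'el\`ene, J.-L., Skorobogatov, A.: {\it The Brauer--Grothendieck group}, Springer (2021).

\bibitem[EHIK21]{EHIK21} Elmanto, E., Hoyois, M., Iwasa, R., Kelly, S.: {\it Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. {\bf 379} (2021).

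\bibitem[EM23]{EM23} Elmanto, E., Morrow, M.: {\it Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.

\bibitem[EW16]{EW16} Esnault, H., Wittenberg, O.: {\it On the cycle class map for zero-cycles over local fields}, with an appendix by S.~Bloch, Ann. Sci. ENS {\bf 49} (2016).

\bibitem[FK18]{FK18} Fujiwara, K., Kato, F.: {\it Foundations of rigid geometry I}, European Math. Soc. (2018).

\bibitem[Gab94]{Gab94} Gabber, O.: {\it Affine analog of the proper base change theorem}, Israel J. Math. {\bf 87} (1994).

\bibitem[GL00]{GL00} Geisser, T., Levine, M.: {\it The $K$-theory of fields in characteristic $p$}, Invent. math. {\bf 139} (2000).

\bibitem[HHK14]{HHK14} Harbater, D., Hartmann, J., Krashen, D.: {\it Local-global principles for Galois cohomology}, Comment. Math. Helv. {\bf 89} (2014).

\bibitem[KEW16]{KEW16} Kerz, M., Esnault, H., Wittenberg, O.: {\it A restriction isomorphism for cycles of relative dimension zero}, Camb. J. Math. {\bf 4} (2016).

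\bibitem[KR26]{KR26} Krishna, A., Rathore, J.: {\it Unramified cohomology and Brauer--Manin pairing}, arXiv:2609.09127.

\bibitem[Lev08]{Lev08} Levine, M.: {\it The homotopy coniveau tower}, J. Topol. {\bf 1} (2008).

\bibitem[L\"u18]{Lu18} L\"uders, M.: {\it On a base change conjecture for higher zero-cycles}, Homology Homotopy Appl. {\bf 20} (2018).

\bibitem[L\"u19]{Lu19} L\"uders, M.: {\it A restriction isomorphism for zero-cycles with coefficients in Milnor $K$-theory}, Camb. J. Math. {\bf 7} (2019).

\bibitem[Mor18]{Mor18} Morrow, M.: {\it Pro unitality and pro excision in algebraic $K$-theory and cyclic homology}, J. reine angew. Math. {\bf 736} (2018).

\bibitem[RG71]{RG71} Raynaud, M., Gruson, L.: {\it Crit\`eres de platitude et de projectivit\'e}, Invent. math. {\bf 13} (1971).

\bibitem[SS10]{SS10} Saito, S., Sato, K.: {\it A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. {\bf 172} (2010).

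\bibitem[Sch33]{Sch33} Schmidt, F. K.: {\it Mehrfach perfekte K\"orper}, Math. Ann. {\bf 108} (1933).

\bibitem[Sus83]{Sus83} Suslin, A.: {\it On the $K$-theory of algebraically closed fields}, Invent. math. {\bf 73} (1983).

\bibitem[SV00]{SV00} Suslin, A., Voevodsky, V.: {\it Bloch--Kato conjecture and motivic cohomology with finite coefficients}, in The arithmetic and geometry of algebraic cycles (Banff, 1998), Kluwer (2000).

\bibitem[Voe11]{Voe11} Voevodsky, V.: {\it On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. {\bf 174} (2011).

\end{thebibliography}

\end{document}
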